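\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
\large Diameters of universal covers with nonnegative Ricci curvature.
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let a finite group $G$ act by isometries on a closed $n$-manifold $X$ with nonnegative Ricci curvature and $b_1(X)=0$. We prove that $\diam(X)/\diam(X/G)$ is at most $n^C$, and also at most $(3+\log|G|)^C$, where $C$ is an absolute constant. The first bound is a polynomial form of the Kapovitch--Wilking diameter ratio theorem for these manifolds. The second is Petrunin's polylogarithmic conjecture for them, with no restriction on the group or the dimension. We give examples with ratio of order at least $\sqrt n/\log n$, which show that both bounds are optimal up to the value of $C$.
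\end{abstract}

\section{Introduction}

\subsection{Diameter}

How much larger than a compact manifold can its compact universal cover be? Petrunin raised this question in \cite{petrunin}. The expected answer, stated in \cite{zamora} in terms of Cayley graphs, is the following.

\begin{conjecture}[Petrunin]\label{conj}
\rm If $M$ is a closed Riemannian manifold with finite fundamental group $G$, then $\diam(\tilde M)/\diam(M)\le(3+\log|G|)^C$.
\end{conjecture}

Throughout, $C$ and $c$ denote positive absolute constants which may change from line to line.

For a finite group $G$ of isometries of a compact geodesic space $X$ with $b_1(X)=0$, Zamora \cite{zamora} bounded $\diam(X)/\diam(X/G)$ by $4\sqrt{|G|}$. The work of Benjamini--Finucane--Tessera \cite{bft} gives $|G|^{o(1)}$. For $n$-manifolds with $\Ric\ge0$, the diameter ratio theorem of Kapovitch--Wilking \cite{kw} bounds $\diam(\tilde M)/\diam(M)$ by a non-effective function of $n$.

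These last two results rest on finding nilpotent subgroups of controlled index. Recent work on approximate groups \cite{quant,jt} makes such indices effective, with bounds $\exp(n^C)$ for doubling constant $2^n$. Our main results give polynomial bounds on the ratio.

\begin{theorem}\label{thm:dim}
\rm Let $X$ be a closed connected Riemannian $n$-manifold with $\Ric\ge0$ and $b_1(X)=0$, and let $G$ be a finite group of isometries of $X$. Then
\[ \frac{\diam(X)}{\diam(X/G)}\le n^C. \]
In particular, $\diam(\tilde M)\le n^C\diam(M)$ for every closed $n$-manifold $M$ with $\Ric\ge0$ and finite fundamental group.
\end{theorem}

\begin{theorem}\label{thm:order}
\rm Under the same hypotheses, in every dimension,
\[ \frac{\diam(X)}{\diam(X/G)}\le(3+\log|G|)^C. \]
In particular, Conjecture \ref{conj} holds when $\Ric\ge0$.
\end{theorem}

Polynomial growth does occur.

\begin{theorem}\label{thm:example}
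\rm For each large $n$ there is a closed $n$-manifold $M$ with $\Ric\ge0$ and finite cyclic fundamental group such that $\diam(\tilde M)/\diam(M)\ge c\sqrt n/\log n$.
\end{theorem}

We do not prove Conjecture \ref{conj} without the curvature assumption. Theorems \ref{thm:dim} and \ref{thm:order} use the classification of finite simple groups. They do not assume Babai's conjecture on the diameters of those groups.

\subsection{Spectral gap and Kazhdan constant}

For a finite group $N$ of isometries of $X$, let $\lambda(N)$ be the least positive eigenvalue of $-\Delta$ on $N$-invariant functions, and let $\lambda_1=\lambda(\{1\})$. The hypothesis $b_1(X)=0$ enters only through the next inequality, whose constant depends neither on the dimension nor on the groups.

\begin{theorem}\label{thm:abelian}
\rm Let $X$ be as in Theorem \ref{thm:dim}, and let $N\trianglelefteq N'$ be finite groups of isometries with $N'/N$ abelian. Then $\lambda(N')\le C\lambda(N)$.
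\end{theorem}

In \cite{zamora}, Kazhdan constants are bounded for abelian groups, and non-abelian analogues are asked for. By the \v{S}varc--Milnor Lemma, our theorems provide them for the Cayley graphs arising here.

\begin{corollary}
\rm In Theorem \ref{thm:dim}, fix $p\in X$ and let $S=\{g\in G: d(p,gp)\le3\diam(X/G)\}$. Then the Cayley graph $\Gamma(G,S)$ has diameter at most $m^C$, where $m=\min\{n,3+\log|G|\}$. Hence the Kazhdan constant of $(G,S)$ is at least $m^{-C}$.
\end{corollary}

\subsection{Outline}

Section \ref{sec:examples} proves Theorem \ref{thm:example}, and Section \ref{sec:prelim} collects the known results we use. In Section \ref{sec:abelian} we prove Theorem \ref{thm:abelian} by applying Bochner's formula to a Ginzburg--Landau minimizer.

Section \ref{sec:simple} treats simple groups. Curvature forces the entropy of the heat kernel to be nearly concave in $\log t$. A large diameter ratio therefore produces a very dense set of short elements, and for dense sets we can prove Babai's bound.

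Section \ref{sec:order} combines the abelian and simple cases into Theorem \ref{thm:order}. Section \ref{sec:dim} deduces Theorem \ref{thm:dim} by passing to a quotient group of order $\exp(n^C)$.

\section{Examples and further problems}\label{sec:examples}

The examples are obtained by surgery in the manner of Sha--Yang \cite{sy}. We use an explicit model in order to track the dimension.

\begin{proof}[Proof of Theorem \ref{thm:example}:]
Let $m=\lceil\log_2n\rceil$, $k=n-m$ and $r=1/100$. The metric $dt^2+\psi(t)^2d\theta^2+h(t)^2g_{\mathbb S^{m-1}}$ has Ricci eigenvalues
\[ -\frac{\psi''}\psi-(m-1)\frac{h''}h,\qquad -\frac{\psi''}\psi-(m-1)\frac{\psi'h'}{\psi h},\qquad (m-2)\frac{1-h'^2}{h^2}-\frac{h''}h-\frac{\psi'h'}{\psi h}. \]
The function $F(x)=1-(r/x)^{m-2}-x^2$ is concave. Its first zero $x_0$ and its maximum point $x_*$ lie in $(r,2r)$. Take $h$ increasing from $h(0)=x_0$ with $h'=\sqrt{F(h)}$, and take $\psi=ah'$ with $a=2/F'(x_0)\ge c/m$. This is the Schwarzschild--de Sitter metric. It is smooth on $D^2\times\mathbb S^{m-1}$, with Einstein constant $m$.

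At the time $t_*$ when $h=x_*$, we have $\psi'=ah''=0$ and $\psi''<0$. Choose a smooth convex $\zeta$ with $\zeta(y)=y$ for $y\ge\sigma$, $\zeta(y)=0$ for $y\le-\sigma$, and $\zeta'(0)=1/2$. Near $t_*$ replace $\psi'$ by $\zeta(\psi')$, and afterwards keep $\psi$ equal to a constant $b\ge c/m$.

For small $\sigma$ the three eigenvalues stay nonnegative in the modified zone. For the first, $h''=O(\sigma)$ and $-\psi''$ is bounded away from zero before $t_*$, while both terms are nonnegative after $t_*$. For the second, use $\zeta\le2\sigma\zeta'$ on $[-\sigma,\sigma]$. The third is at least $m-2-O(\sigma)$.

Once $\psi$ is constant, $\Ric\ge0$ only requires $F'\le0$ and $0<F\le1$. So we may cut off the exponentially small term $(r/x)^{m-2}$ on $[2r,3r]$. The resulting piece can replace $B\times\mathbb S^1_b$ in $\mathbb S^m\times\mathbb S^1_b$, where $B$ is a ball of radius $1/20$ and $\mathbb S^1_b$ has radius $b$.

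As $k\le2^m$, there are $k$ such balls in $\mathbb S^m$ at mutual distance at least $1/10$. In $\mathbb S^m\times(\mathbb S^1_b)^k$, perform the replacement on the $i$-th circle over the $i$-th ball, for every $i$. We get a simply connected $n$-manifold $X$ with $\Ric\ge0$, on which the torus $\mathbb T^k$ acts with $\diam(X/\mathbb T^k)\le C$.

Take $x$ outside the balls. A path from $(x,0,\dots,0)$ to $(x,\pi,\dots,\pi)$ which visits $j$ modified regions has length at least $\max\{(j-1)/10,\ \pi b\sqrt{k-j}\}$. Thus $\diam(X)\ge c\sqrt k/m$. The nontrivial isotropy groups are the coordinate circles, so $\mathbb T^k$ has arbitrarily dense finite cyclic subgroups $G$ acting freely. Take $M=X/G$.
\end{proof}

Taking $G=(\mathbb Z/k)^k$ instead shows that the exponent in Theorem \ref{thm:order} is also at least $1/2$. We do not know the best exponents. Nor do we know whether Theorem \ref{thm:dim} holds under the weaker assumption $\Ric\ge-n^{-C}\diam(X/G)^{-2}$.

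\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

From now on $X$ and $G$ are as in Theorem \ref{thm:dim}, the volume measure is normalized to have mass $1$, and $\eps=\diam(X/G)$. Given $N\trianglelefteq G$ and a base point $p$, we put
\[ L=3+\log_2|G/N|,\qquad |g|=d(p,gNp)\quad\text{for }g\in G/N. \]
For $H\le G/N$, the symbols $X/H$ and $\lambda(H)$ refer to the preimage of $H$ in $G$. We let $\gamma(H)$ be the least $r$ such that $H$ is generated by elements with $|g|\le r$. Generating sets are symmetric and contain $1$. A \textit{semisimple} group is a direct product of non-abelian simple groups.

We often use the following consequence of the pigeonhole principle on cosets. If a symmetric set $A$ has density $\alpha$ in a finite group, then $A^2\cap H$ has density at least $\alpha$ in every subgroup $H$.

\subsection{Heat flow}

Let $P_t=e^{t\Delta}$. Since $\Ric\ge0$, the local Poincar\'e inequalities and Wang's Harnack inequality hold \cite[Sections 4.7 and 5.6]{bgl}:
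\begin{gather}
2t|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2\le2tP_t|\nabla f|^2,\label{eq:poincare}\\
(P_tf(x))^2\le e^{d(x,y)^2/2t}P_t(f^2)(y).\label{eq:wang}
\end{gather}
Hamilton's estimate \cite{hamilton} states that $t|\nabla\log P_tf|^2\le\log(\max f/P_tf)$ for $f>0$. For sets $A,B$ at distance $\rho$, the Davies--Gaffney inequality \cite{davies} gives $\int_AP_t1_B\le e^{-\rho^2/4t}$. If $A,B$ are $N$-invariant, the Gromov--Milman inequality \cite{gm} gives $\vol(A)\vol(B)\le Ce^{-c\rho\sqrt{\lambda(N)}}$.

By (\ref{eq:poincare}) with $t=1/\lambda$, a scalar or vector valued solution of $\Delta f=-\lambda f$ satisfies
\begin{equation}\label{eq:lip}
\mathrm{Lip}(f)\le2\sqrt\lambda\,\max|f|.
\end{equation}

\begin{lemma}\label{lem:basic}
\rm Let $N\trianglelefteq G$ and $H\le G/N$.
\begin{enumerate}
\item[(a)] $\frac12\lambda(N)^{-1/2}\le\diam(X/N)\le2\eps+CL\lambda(N)^{-1/2}$, and $\diam(X)\le Cn\lambda_1^{-1/2}$.
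\item[(b)] $\gamma(H)\le2\diam(X/H)\le4[G/N:H]\eps$.
\item[(c)] The density of $\{g:|g|\le\tau+\eps\}$ in $G/N$ is at least the volume of the $\tau$-neighborhood of $Np$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lower bound in (a) follows from (\ref{eq:lip}). The closed $\eps$-neighborhood of an $N$-orbit has volume at least $1/|G/N|$. By Bishop--Gromov, a ball of radius $\diam(X)/4$ has volume at least $4^{-n}$. Now Gromov--Milman gives both upper bounds.

In (b), the first inequality is the \v{S}varc--Milnor Lemma. The second holds because $X/H$ is covered by $[G/N:H]$ balls of radius $\eps$.

For (c), averaging gives $x$ such that the density of $\{g:d(p,gNx)\le\tau\}$ is at least the stated volume. Translating $x$ by $G$, we may assume $d(p,x)\le\eps$.
\end{proof}

\subsection{Finite groups}

We use the following facts, in which $T$ is a non-abelian finite simple group.
\begin{enumerate}
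\item[(F1)] A solvable group $Q\ne1$ has derived length at most $3\log_2\log_2|Q|+9$ \cite{glasby}.
\item[(F2)] A primitive permutation group of degree $d$ has composition length at most $3\log_2d$ \cite{gprv}.
\item[(F3)] $\mathrm{Out}(T)$ has derived length at most $3$ and order at most $C\log|T|$.
\item[(F4)] If $1\ne h\in T$, every element of $T$ is a product of at most $C\log|T|$ conjugates of $h$ \cite{ls}. Every element of $\Alt(d)$ is a product of at most $C$ elements consisting of $\lfloor d/3\rfloor$ disjoint $3$-cycles \cite{ls}.
\item[(F5)] If $T$ is of Lie type and has a nontrivial projective representation of dimension $m$, then $\log|T|\le C(\log m)^2$. For $m\ge5$, nontrivial representations of $\SL_m(q)$ have dimension at least $q^{m-1}-1$ \cite{lanseitz}. Faithful representations of the double cover of $\Alt(d)$ have dimension at least $2^{d/2-2}$ (Schur). All representations are in characteristic zero.
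\item[(F6)] If $T$ is of Lie type and rank $r$, its connected Cayley graphs have diameter at most $(\log|T|)^{C(r)}$ \cite{bgt,ps}.
\item[(F7)] If $A\subset\SL_m(q)$ has density $\alpha$, then $AA^{-1}AA^{-1}$ contains a subgroup $\SL_{m'}(q)$ of density at least $\alpha^C$ \cite{ekl}.
\item[(F8)] A finite subgroup of $U(m)$ has an abelian normal subgroup of index at most $\exp(Cm^3)$ (Jordan, Frobenius).
\end{enumerate}

For a finite group $Q$, let $\Theta(Q)$ be the smallest normal subgroup whose quotient is the direct product of an abelian and a semisimple group. Let $\ell(Q)$ be the least $j$ with $\Theta^j(Q)=1$. This number does not increase under passage to quotients or normal subgroups. It is subadditive in extensions. For a subdirect product it is the maximum over the factors.

\begin{lemma}\label{lem:length}
\rm $\ell(Q)\le C\log(3+\log_2|Q|)$.
\end{lemma}

\begin{proof}
A permutation group with orbits of size at most $k$ has $\ell\le3\log_2k$. To see this, we may assume it is transitive. It acts primitively on a system of $d\ge2$ blocks, and the kernel has orbits of size at most $k/d$. So (F2) and induction apply.

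Now let $R$ be the solvable radical of $Q$. Then $Q/R$ permutes the at most $\log_2|Q|$ simple factors of its socle, and the kernel has $\ell\le4$ by (F3). Apply (F1) to $R$.
\end{proof}

\section{Abelian groups}\label{sec:abelian}

\begin{proof}[Proof of Theorem \ref{thm:abelian}:]
Rescale so that $\lambda(N)=1$, and suppose $\mu=\lambda(N')$ is larger than a suitable absolute constant. There is a character $\chi\ne1$ of $N'/N$ and a complex function $f_0$ with $\Delta f_0=-f_0$, $\int|f_0|^2=1$ and $f_0\circ g=\chi(g)f_0$. As $|f_0|$ is $N'$-invariant, $\Var|f_0|\le1/\mu$. Among all $H^1$ functions with this equivariance, minimize
\[ J(f)=\int|\nabla f|^2+8(1-|f|^2)^2. \]
Projection to the unit disc does not increase $J$. So there is a minimizer $f$ with $|f|\le1$, and it is a smooth solution of $\Delta f=-16(1-u)f$, where $u=|f|^2$. Testing with the projection of $f_0$ gives
\[ J(f)\le1+32\int(1-|f_0|)^2\le1+64/\mu\le2. \]
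Hence the mean $\bar u$ of $u$ is at least $1/2$. Also $|\nabla f|\le C$, by (\ref{eq:poincare}) and the identity $f=P_1f-\int_0^1P_t\Delta f\,dt$.

We claim that $E=\int|\nabla u|^2$ vanishes. As $u$ is $N'$-invariant, $\Var u\le E/\mu$. So $\Omega=\{u<\bar u/2\}$ has volume at most $16E/\mu$.

Write $f=f_1+if_2$ and consider the $N'$-invariant $1$-form $j=f_1df_2-f_2df_1$. It is coclosed, and
\[ u\,dj=du\wedge j,\qquad u|\nabla f|^2=|j|^2+\tfrac14|\nabla u|^2. \]
Thus $|dj|\le C|\nabla u|$ off $\Omega$, while $|j|,|dj|\le C$ everywhere. Bochner's formula gives $\int|\nabla j|^2\le\int|dj|^2\le CE$. Consequently $q=|j|^2$ satisfies $\Var q\le CE/\mu$.

Let $\bar q=\int q$. Multiply $\frac12\Delta u=|\nabla f|^2-16u(1-u)$ by $\bar u-u$, which has mean zero, and integrate:
\[ \frac E2=\int(\bar u-u)\Big(|\nabla f|^2-16u(1-u)-\frac{\bar q}{\bar u}+16\bar u(1-\bar u)\Big). \]
The integrand is bounded, so $\Omega$ contributes at most $CE/\mu$. Off $\Omega$ we have $u\ge1/4$ and $\bar u-u\le u$, so the integrand is at most
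\[ \tfrac14|\nabla u|^2+C|u-\bar u|\big(|q-\bar q|+|u-\bar u|\big). \]
Therefore $E/2\le E/4+CE/\mu$, and $E=0$.

So $|f|$ is a positive constant. Since $b_1(X)=0$, we have $f=|f|e^{i\theta}$ for a real function $\theta$. Each $\theta\circ g-\theta$ is constant and has mean zero. Hence $\chi=1$, a contradiction.
\end{proof}

\section{Simple groups}\label{sec:simple}

The goal of this section is the following.

\begin{proposition}\label{prop:simple}
\rm If $G/N$ is non-abelian and simple, then $\diam(X/N)\le L^C\eps$.
\end{proposition}

\subsection{Entropy}

\begin{lemma}\label{lem:entropy}
\rm Let $N\trianglelefteq G$, $\lambda=\lambda(N)$, and $4L^2\eps^2\le s\le1/\lambda$. For some base point, the set $\{g:|g|\le6\sqrt{Ls}\}$ has density at least $ce^{-2\beta L}$ in $G/N$, where
\[ \beta=\frac{\log(2L/(\lambda s))}{\log(s/(2L^2\eps^2))}. \]
\end{lemma}

\begin{proof}
Let $p_t(x,y)$ be the heat kernel averaged over $N$. Put
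\[ \Ent(t)=\iint p_t\log p_t,\qquad I(t)=-\Ent'(t)=\iint\frac{|\nabla_xp_t|^2}{p_t}. \]
Recall that $I'(t)=-2\iint p_t\Gamma_2(\log p_t)\le0$, where $\Gamma_2(\varphi)=|\nabla^2\varphi|^2+\Ric(\nabla\varphi,\nabla\varphi)$.

Averaging (\ref{eq:wang}) over the $\eps$-neighborhood of $Nx$ gives $p_{2t}(x,x)\le e^{\eps^2/2t}|G/N|$. So $p_t\le e^L$ for $t\ge\eps^2$. It follows that $\Ent(\eps^2)\le L$, and that $I(t)\le2L/t$ for $t\ge2\eps^2$. By the spectral gap, $\Ent(2L/\lambda)\le\iint(p_{2L/\lambda}-1)^2\le1$. Since $\int_{\eps^2}^\infty I\le L$, we can fix $t\in[2\eps^2,s/L^2]$ with
\begin{equation}\label{eq:goodtime}
tI(t)\le L/\log(s/(2L^2\eps^2)).
\end{equation}

We show that $rI(r)$ is essentially no larger than $tI(t)$ for $r\ge s$. For a unit vector $\xi\in T_xX$, let $F_r(\xi)=\int(\partial_\xi p_r)^2/p_r\,dy$. The left inequality of (\ref{eq:poincare}), applied to $\partial_\xi\log p_r(x,\cdot)$, gives $F_r(\xi)\le1/(2r)$. Hence the map
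\[ \Psi:X\to L^2(X),\qquad\Psi(x)=\sqrt{p_r(x,\cdot)}, \]
is $(8r)^{-1/2}$-Lipschitz. Its energy is $\int\|\nabla\Psi\|^2=I(r)/4$.

For a unit vector $a\in L^2(X)$, the right inequality of (\ref{eq:poincare}) bounds the variance of $\langle\Psi,a\rangle$ under $p_t(x,\cdot)$ by $t/(4r)$. Since $\int\partial_\xi p_t\,dy=0$, Cauchy--Schwarz gives $\langle\partial_\xi P_t\Psi,a\rangle^2\le F_t(\xi)\,t/(4r)$. Maximize over $a$, sum over an orthonormal basis of $T_xX$, and integrate in $x$. This gives the first of the inequalities
\begin{equation}\label{eq:concave}
\frac{tI(t)}{4r}\ge\int\|\nabla P_t\Psi\|^2\ge\frac{I(r)}4-2t\int\|\Delta\Psi\|^2.
\end{equation}
The second follows from the spectral theorem.

Hamilton's estimate gives $r|\nabla\log p_r|^2\le2(L-\log p_r)$. So by Bochner's formula,
\begin{align*}
\int\|\Delta\Psi\|^2=\iint\Gamma_2(\sqrt{p_r})&\le\frac12\iint p_r\Gamma_2(\log p_r)+\frac18\iint p_r|\nabla\log p_r|^4\\
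&\le-\frac{I'(r)}4+\frac{CL^2}{r^2}.
\end{align*}
Now (\ref{eq:concave}) yields $I(r)\le tI(t)/r-2tI'(r)+CL^2t/r^2$. Integrating over $[s,2L/\lambda]$ and using (\ref{eq:goodtime}), we get $\Ent(s)\le\beta L+C$.

Choose the base point $x$ so that $\int p_s\log p_s(x,y)\,dy\le\Ent(s)$. Let $U$ be the neighborhood of $Nx$ of radius $\eps+4\sqrt{Ls}$. By (\ref{eq:wang}), averaged as before, and Davies--Gaffney, we have $(P_s1_{X\setminus U}(x))^2\le e^{-3L}$. So $U$ carries at least half of the mass of $p_s(x,\cdot)$. Jensen's inequality then gives $\vol(U)\ge\frac14e^{-2\Ent(s)}$. Apply Lemma \ref{lem:basic}(c).
\end{proof}

\subsection{Dense generating sets}

Here $T$ is a large non-abelian simple group and $L=3+\log_2|T|$. The comparison of entropy with covariance in the next proof adapts an idea from Ozawa's proof of Gromov's theorem \cite{ozawa}.

\begin{lemma}\label{lem:subgroup}
\rm Suppose a generating set $A$ of $T$ contains a subgroup $H\ne1$ whose nontrivial irreducible representations have dimension at least $L^{100}$. Then $\diam\Gamma(T,A)\le L^{40}$.
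\end{lemma}

\begin{proof}
Suppose not. Replacing $A$ by a power, we may assume the diameter lies in $[L^{40}/2,2L^{40}]$. Following Babai--Szemer\'edi, choose $a_{i+1}\in A\setminus Y_i^{-1}Y_i$ for as long as possible, where $Y_i=\{1,a_1\}\cdots\{1,a_i\}$. As $|Y_i|=2^i$, this stops within $L$ steps. So $S=\{a_i^{\pm1}\}\cup H$ generates $T$, with diameter $d\in[L^{40}/2,4L^{41}]$.

Let $T$ act on real $\ell^2(T)$ by left translation, and let $\Pi_K$ denote averaging over a subgroup $K$. Put
\[ \mathcal L_0=\sum_i(2-a_i-a_i^{-1})+(1-\Pi_H). \]
Its least positive eigenvalue satisfies $\mu_0\le CL^3/d^2$. To see this, test on $\exp(-3L|x|_S/d)$, where $|x|_S$ is word length. Almost all of the $\ell^2$ mass of this function lies in the ball of radius $d/3$, which contains at most half of $T$.

By (F4), a set $Y$ with $|Y|\le|T|/2$ grows by a factor $1+c/L$ when multiplied by a suitable conjugate of $H$. So $T$ is a product of $k\le CL^2$ conjugates of $H$. Include these in a list $H=H_0,H_1,\dots,H_m$ with $m\le kd$, in which each term after the first is the conjugate of an earlier one by an element of $S$.

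Let $\mathcal L_j=\mathcal L_{j-1}+(1-\Pi_{H_j})$, with least positive eigenvalue $\mu_j$. Every unit vector of mean zero is moved by at least $\sqrt2$ by some element of $T$, so $\mu_m\ge1/(2k^2)$. We claim that
\begin{equation}\label{eq:step}
\mu_j\le\mu_{j-1}(1+CL^2\mu_{j-1}+CL^{-99}).
\end{equation}
Since $m(L^2\mu_0+L^{-99})\le CL^{-33}$, the claim implies $\mu_m\le2\mu_0\le CL^{-77}$, a contradiction.

To prove (\ref{eq:step}), write $\mathcal L=\mathcal L_{j-1}$ and $\mu=\mu_{j-1}$, and let $v$ be a unit $\mu$-eigenvector. The entropy of the probability measure $\nu_t=e^{-t\mathcal L}\delta_1$ lies in $[0,L]$. Its derivative is at least $4\langle\mathcal L\sqrt{\nu_t},\sqrt{\nu_t}\rangle$. So for some $t\le1/\mu$, the measure $\nu=\nu_t$ satisfies $\langle\mathcal L\sqrt\nu,\sqrt\nu\rangle\le L\mu/4$.

Each element of $H_j$ then moves $\sqrt\nu$ by at most $\sigma=3\sqrt{L\mu}$. By convexity of the squared Hellinger distance, $\bar\nu=\Pi_{H_j}\nu$ satisfies $\|\sqrt\nu-\sqrt{\bar\nu}\|\le\sigma$.

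Let $\xi$ be a unit vector with $\Pi_{H_j}\xi=0$. The operator $\sum_x\bar\nu(x)\,xv\otimes xv$ is positive, has trace $1$, and commutes with $H_j$. Its eigenvalues on $\ker\Pi_{H_j}$ have multiplicity at least $L^{100}$, so $\sum\bar\nu(x)\langle xv,\xi\rangle^2\le L^{-100}$. Using $\nu-\bar\nu=(\sqrt\nu-\sqrt{\bar\nu})^2+2\sqrt{\bar\nu}(\sqrt\nu-\sqrt{\bar\nu})$, we get
\[ e^{-t\mu}|\langle v,\xi\rangle|=\Big|\sum_x(\nu-\bar\nu)(x)\langle xv,\xi\rangle\Big|\le\sigma^2+2\sigma L^{-50}. \]
This bounds $\|(1-\Pi_{H_j})v\|$, and testing $\mathcal L_j$ on $v$ gives (\ref{eq:step}).
\end{proof}

\begin{lemma}\label{lem:dense}
\rm There are absolute constants $\eta,C_0>0$ such that $\diam\Gamma(T,A)\le L^{C_0}$ for every generating set $A$ with $|A|\ge|T|^{1-\eta}$.
\end{lemma}

\begin{proof}
For $T=\Alt(d)$ we use Bochert's argument. Call a set of points a \textit{base} if no nontrivial element of $A^2$ fixes it pointwise, and let $\Sigma$ be a base of least size. Then $d^{|\Sigma|}\ge|A|>d^{d/2}$, so the complement of $\Sigma$ is not a base. Hence some $1\ne g\in A^2$ is supported in $\Sigma$.

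Let $g$ move $\alpha$, and take $1\ne h\in A^2$ fixing $\Sigma\setminus\{\alpha\}$ pointwise. The supports of $g$ and $h$ meet exactly in $\alpha$, so $[g,h]$ is a $3$-cycle. Conjugating by words of length at most $d^3$ gives all $3$-cycles. The diameter is thus at most $Cd^4$.

By (F6), it remains to treat classical groups of large rank. Such a group contains, within a Levi subgroup, a central quotient of some $\SL_m(q)$ with $m$ large and $|\SL_m(q)|\ge|T|^{1/4}$. The set $A^2$ has density at least $|T|^{-\eta}$ in it. For small $\eta$, (F7) shows that $A^8$ contains a central quotient of $\SL_{m'}(q)$ with $m'\ge m/2$. As $L\le Cm^2\log q$, (F5) lets us apply Lemma \ref{lem:subgroup} to $A^8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:simple}:]
By Lemma \ref{lem:basic}(b) we may assume $T=G/N$ is large. Let $\lambda=\lambda(N)$. By Lemma \ref{lem:basic}(a) it suffices to rule out $\lambda\eps^2\le L^{-b}$ for a large absolute constant $b$.

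Assuming this inequality, apply Lemma \ref{lem:entropy} with $s=L^{-2C_0-4}/\lambda$. If $b$ is large enough, then $\beta\le\eta/4$. So the generating set $\{g:|g|\le6\sqrt{Ls}\}$ has at least $|T|^{1-\eta}$ elements. By Lemma \ref{lem:dense},
\[ \diam(X/N)\le2\eps+6L^{C_0}\sqrt{Ls}<\tfrac12\lambda^{-1/2}. \]
This contradicts Lemma \ref{lem:basic}(a).
\end{proof}

\section{Diameter bounds in terms of the order}\label{sec:order}

Applying Proposition \ref{prop:simple} along a normal series would lose a power of $L$ at each step. The next result avoids this loss.

\begin{proposition}\label{prop:socle}
\rm Let $N\trianglelefteq G$. For any base point, every element $g$ of a semisimple normal subgroup of $G/N$ satisfies $|g|\le L^C\eps$.
\end{proposition}

The proof adapts the commutator method of Milnor and Wilson, as developed by Eberhard--Maini--Sabatini--Tracey \cite{emst}.

Let $W\le G/N$. Subgroup chains in $G/N$ have length less than $L$. So the normal closure of a subset of $W$ is generated by its conjugates under words of length at most $L$ in generators of $W$. Taking a normal closure in $W$ therefore adds at most $2L\gamma(W)$ to $\gamma$, and
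\begin{equation}\label{eq:comm}
\gamma([U,U'])\le2\gamma(U)+2\gamma(U')+2L\gamma(W)\qquad\text{for }U,U'\trianglelefteq W.
\end{equation}

Fix a perfect subgroup $T\le G/N$. Consider epimorphisms $\varphi:H\to Q$ with $H\le G/N$ and $T\le\ker\varphi$. Define the \textit{cost} of $\varphi$ as the least $\gamma(Z)$ over all $Z\trianglelefteq H$ with $T\le Z\le\ker\varphi$.

\begin{lemma}\label{lem:cost}
\rm Let $\varphi:H\to Q$ be as above, with $Q$ of composition length at most $k\le L$. Let $r\ge[G/N:H]\eps$. Suppose $r$ bounds the cost of every such epimorphism from a subgroup of index at most $k$ in $H$ onto a primitive group of degree at most $k$. Then $\varphi$ has cost at most $L^Cr$.
\end{lemma}

\begin{proof}
Let $R$ be the solvable radical of $Q$. Let $\Omega$ be the set of simple factors of the socle of $Q/R$, so that $|\Omega|\le k$. For $\omega\in\Omega$, let $C_\omega\le H$ be the subgroup centralizing $\omega$. By (F3), the subgroup acting on $\omega$ by inner automorphisms has index at most $CL^2$ in $H$. Its quotient by $C_\omega$ is simple. So Proposition \ref{prop:simple} and Lemma \ref{lem:basic}(b) give $\gamma(C_\omega)\le r_1$, where $r_1=L^Cr$. Enlarge $C$ so that $r_1\ge10L^2r$.

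Let $\Sigma$ be a block for $H$ in one of its orbits on $\Omega$. Its stabilizer $H_\Sigma$ has index at most $k$, so $\gamma(H_\Sigma)\le4Lr$. We construct by induction subgroups $Z_\Sigma\trianglelefteq H_\Sigma$ with
\[ T\le Z_\Sigma\le\bigcap_{\omega\in\Sigma}C_\omega,\qquad\gamma(Z_\Sigma)+r_1\le2|\Sigma|^6r_1. \]
For $\Sigma=\{\omega\}$, take $C_\omega$. Otherwise split $\Sigma$ into blocks $\Sigma_1,\dots,\Sigma_d$, with $d\ge2$, which $H_\Sigma$ permutes primitively. By hypothesis there is $K\trianglelefteq H_\Sigma$ which contains $T$, stabilizes each $\Sigma_i$, and has $\gamma(K)\le r$.

The groups $U_i=[K,Z_{\Sigma_i}]\le K\cap Z_{\Sigma_i}$ are normal in $K$. By (\ref{eq:comm}) in $H_{\Sigma_i}$, they satisfy $\gamma(U_i)\le2\gamma(Z_{\Sigma_i})+r_1$. Form the iterated commutator of $U_1,\dots,U_d$ along a binary tree of depth $\lceil\log_2d\rceil$. It lies in every $U_i$, and it contains $T$ because $T$ is perfect. Let $Z_\Sigma$ be its normal closure in $H_\Sigma$. By (\ref{eq:comm}) in $K$,
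\[ \gamma(Z_\Sigma)+r_1\le9d^2\max_i\big(\gamma(Z_{\Sigma_i})+r_1\big). \]
Since $9d^2\le d^6$ and $|\Sigma|=d|\Sigma_i|$, the induction is complete.

In the same way, take the iterated commutator of the groups $Z_\Sigma$ over all orbits $\Sigma$. This gives $Z\trianglelefteq H$ with $T\le Z$, $\varphi(Z)\le R$ and $\gamma(Z)\le L^Cr$. If $\Omega$ is empty, take $Z=H$. By (F1), after $C\log L$ steps the derived series of $Z$ lies in $\ker\varphi$. By (\ref{eq:comm}), that term has $\gamma\le L^Cr$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:socle}:]
There are at most $L$ simple factors, so it suffices to treat one factor $T$. Let $H=T\times C_{G/N}(T)$, which has index at most $CL^2$. Apply Lemma \ref{lem:cost} three times in succession, starting from $H\to H/T$. By (F2), the primitive groups met at the three stages have degrees at most
\[ L,\qquad3\log_2L,\qquad3\log_2(3\log_2L). \]
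Those of the last stage have order at most $CL$. The corresponding kernels have index at most $L^C$, so their cost is at most $L^C\eps$ by Lemma \ref{lem:basic}(b). Hence $\gamma(T)\le L^C\eps$, and some $1\ne h\in T$ has $|h|\le L^C\eps$.

By Proposition \ref{prop:simple} applied to $H/C_{G/N}(T)$, every inner automorphism of $T$ is induced by an element of length at most $L^C\eps$. So all $T$-conjugates of $h$ have length at most $L^C\eps$, and (F4) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}:]
By Lemma \ref{lem:basic}(a) it is enough to show that for every $N\trianglelefteq G$,
\begin{equation}\label{eq:gap}
\lambda(N)\eps^2\ge L^{-C}.
\end{equation}
Lemma \ref{lem:length} gives normal subgroups $G=N_0\ge\dots\ge N_m=N$ of $G$, with $m\le C\log L$, such that each factor is abelian or semisimple. By Lemma \ref{lem:basic}(a), $\lambda(G)\eps^2\ge1/4$.

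If $N_i/N_{i+1}$ is abelian, then $\lambda(N_{i+1})\ge c\lambda(N_i)$ by Theorem \ref{thm:abelian}.

Suppose $N_i/N_{i+1}$ is semisimple and $\lambda(N_{i+1})<\lambda(N_i)$. A real eigenfunction $f$ realizing $\lambda(N_{i+1})$ then has average zero on $N_i$-orbits. Take the base point $p$ where $|f|$ is maximal. Some $g\in N_i$ has $f(gp)f(p)\le0$. So (\ref{eq:lip}) and Proposition \ref{prop:socle} give $\lambda(N_{i+1})\eps^2\ge L^{-C}$.

In all cases $\lambda(N_{i+1})\eps^2\ge\min\{c\lambda(N_i)\eps^2,L^{-C}\}$. Since $c^m\ge L^{-C}$, (\ref{eq:gap}) follows.
\end{proof}

\section{Diameter bounds in terms of the dimension}\label{sec:dim}

\begin{proposition}\label{prop:dichotomy}
\rm Let $D$ be a large integer and $\delta=D^{-100}$. Let $Q\le U(V)$ be a finite irreducible group and $v\in V$ a unit vector. Suppose $B=\{g\in Q:\|gv-v\|\le\delta\}$ generates $Q$ and has density at least $e^{-D}$. Let $Z\trianglelefteq Q$ with $\Theta(Z)=1$. Then $\dim V\le2e^D$, and one of the following holds.
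\begin{enumerate}
\item[(i)] $Q$ has an abelian normal subgroup of index at most $\exp(D^C)$.
\item[(ii)] There is an orthogonal decomposition $V=\bigoplus_{\theta\in\Omega}V_\theta$, whose summands are permuted transitively by $Q$ and are each preserved by $Z$, such that $\sum_\theta\|v_\theta\|\le\sqrt{|\Omega|/D}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The average of $|\langle gv,v\rangle|^2$ over $Q$ is $1/\dim V$, which gives the dimension bound. Assume that (ii) fails, and put $r=160D^3$.

\medskip
\noindent\textit{Claim 1: If $N\trianglelefteq Q$ and $Z$ acts on $N$ by inner automorphisms, then some $r$ irreducible constituents of $V|_N$, possibly repeated, have trivial common kernel.}
\medskip

Let $V=\bigoplus_\Omega V_\theta$ be the isotypic decomposition for $N$. Let $\Omega_1$ consist of those $\theta$ with $\|v_\theta\|^2\ge1/(4D|\Omega|)$. As (ii) fails, $\sum_{\Omega_1}\|v_\theta\|\ge\frac12\sqrt{|\Omega|/D}$, so $|\Omega_1|\ge|\Omega|/(4D)$.

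Choose $\theta_1,\dots,\theta_{10D}$ independently and uniformly in $\Omega_1$, and put
\[ Y=\{g\in N:\|gv_{\theta_i}-v_{\theta_i}\|<\|v_{\theta_i}\|\text{ for all }i\}. \]
A given $g\in B^2\cap N$ violates each of these conditions with probability at most $64\delta^2D^2$. So with probability at least $1-1/(10D)$, the set $Y$ contains half of $B^2\cap N$, and hence has density at least $e^{-D}/2$ in $N$.

Let $K_i$ be the kernel of $N$ on $V_{\theta_1}+\dots+V_{\theta_i}$, with $K_0=N$. Call $i$ a \textit{drop} if $K_i\ne K_{i-1}$. At a drop, $K_{i-1}$ has no nonzero fixed vector in $V_{\theta_i}$. So $\mathrm{Re}\langle gv_{\theta_i},v_{\theta_i}\rangle$ has average zero on each coset of $K_{i-1}$, and the $i$-th condition holds on at most $2/3$ of the coset. The earlier conditions are constant on such cosets. So if there are $s$ drops, $Y$ has density at most $(2/3)^s$.

The expected number of drops is therefore at most $4D+1$, and some $i$ is a drop with probability at most $1/2$. Thus some intersection of at most $10D$ kernels acts trivially on half of the summands in $\Omega_1$. These form a proportion at least $1/(8D)$ of $\Omega$. Since $|\Omega|\le2e^D$, with positive probability $16D^2$ random $Q$-translates of this set cover $\Omega$. The corresponding conjugates of the kernels prove the claim.

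\medskip
Let $A$ be a maximal abelian normal subgroup of $Q$ containing the center of $Z$. The semisimple factor of $Z$ centralizes every solvable normal subgroup, so Claim 1 applies to $A$. Hence the dual of $A$ is generated by $r$ characters occurring in $V$. It follows that $A$ has rank at most $r$, and that $Q_1=C_Q(A)$ has index at most $(2e^D)^r$.

Let $E/A$ be maximal among the abelian normal subgroups of $Q/A$ contained in $Q_1/A$. Then $E$ has class at most $2$ and center $A$, and $Z$ centralizes it. In an irreducible representation of $E$ of dimension $m$, the elements acting as scalars form a subgroup of index $m^2$. So Claim 1 gives $|E/A|\le(2e^D)^{2r}$.

At most $|\mathrm{Aut}(E/A)|\,|\mathrm{Hom}(E/A,A)|\le\exp(D^C)$ automorphisms of $E$ are trivial on $A$. So $Q_2=C_Q(E)$ has index at most $\exp(D^C)$ in $Q$. Also $Q_2\cap E=A$, and by the maximality of $E$ the solvable radical of $Q_2/A$ is trivial.

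Write the socle of $Q_2/A$ as $F/A=T_1\times\dots\times T_k$. Then $F$ is the central product of $A$ and quasisimple covers $\hat T_i$ of the $T_i$, and $Z\le F$. An irreducible representation of $F$ which is nontrivial on $s$ of the $\hat T_i$ has dimension at least $2^s$. By Claim 1, $k\le2Dr\le D^5$. Now $|Q_2/A|\le k!\prod|\mathrm{Aut}(T_i)|$. So by (F3) and (F5), conclusion (i) follows from the next claim.

\medskip
\noindent\textit{Claim 2: No $T_i$ is $\Alt(d)$ with $d\ge D^{100}$.}
\medskip

Suppose otherwise. By (F5), $\hat T_i=\Alt(d)$. Its conjugates generate a normal subgroup $M\cong\Alt(d)^{k'}$ with $k'\le D^5$. The group $Q$ acts transitively on the disjoint union of the $k'$ natural $d$-element sets.

Let $W$ be generated by $\lfloor d/3\rfloor$ disjoint $3$-cycles $c_l$ in one factor. Let $\chi$ be a random character of $W$, chosen with probability $\|v_\chi\|^2$. Call $\{l:\chi(c_l)\ne1\}$ its support. A character with support of size $s$ has at least $2^{s-1}$ conjugates under the normalizer of $W$, so $s\le2D$. Therefore
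\begin{equation}\label{eq:cycles}
\sum_l\|c_lv-v\|^2=3\sum_l\mathbb P(\chi(c_l)\ne1)\le6D.
\end{equation}

For a point $x$, let $f(x)$ be the mean of $\|cv-v\|$ over the $3$-cycles $c$ moving $x$. Averaging (\ref{eq:cycles}) over $W$ and summing over the factors gives $\sum f(x)^2\le CD^6$. Moreover $|f(gx)-f(x)|\le2\delta$ for $g\in B$. Let $a=\max f$. Since $B$ generates $Q$, at least $\min\{d,a/(4\delta)\}$ points have $f\ge a/2$. Hence $a\le CD^{-31}$.

A $3$-cycle $(x_1x_2x_3)$ is a word of bounded length in the cycles $(x_iyz)$, for any two further points $y,z$ of the same factor. Averaging over $y,z$, we see that every $3$-cycle moves $v$ by at most $D^{-30}$.

Now take $D^{20}$ independent copies of $\chi$. With probability at least $0.9$ their supports are disjoint, since two given supports meet with probability at most $2D\cdot D^{-60}$. With probability at least $0.9$ their common kernel contains half of $B^2\cap W$, since $\mathbb P(\chi(g)\ne1)\le2\delta^2$ for $g\in B^2\cap W$. This kernel then has index at most $2e^D$. When both events occur, at most $D+1$ of the copies are nontrivial. Hence $\mathbb P(\chi\ne1)\le CD^{-19}$.

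So every element of every such $W$ moves $v$ by at most $D^{-9}$. By (F4), every element of $M$ moves $v$ by at most $CD^{-4}$. Then $M$ has a nonzero fixed vector. This is impossible for a nontrivial normal subgroup of an irreducible group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}:]
We use $n$ only as an upper bound for the dimension, so we may assume it is large. Put $D=n^2$ and $\delta=D^{-100}$. By Lemma \ref{lem:basic}(a), it suffices to rule out $\lambda_1\eps^2\le n^{-b}$ for a large absolute constant $b$. Assume this inequality.

Consider an irreducible $G$-submodule of a complex eigenspace with eigenvalue $0<\lambda\le C_1\lambda_1$, where the absolute constant $C_1$ is specified below. Evaluation gives an equivariant map $\Phi$ from $X$ to the dual module $V$, with $\Delta\Phi=-\lambda\Phi$. Let $Q$ be the image of $G$ in $U(V)$. Normalize so that $\max|\Phi|=1$, attained at $p$, and let $v=\Phi(p)$.

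By (\ref{eq:lip}), $\Phi$ is $2\sqrt\lambda$-Lipschitz. For large $b$ we have $\eps\le\tau:=\delta/(4\sqrt\lambda)$. So every $\Phi(x)$ lies within $\delta$ of the orbit $Qv$, and the set $B$ of Proposition \ref{prop:dichotomy} generates $Q$. By Lemma \ref{lem:basic} and Bishop--Gromov, the density of $B$ is at least
\[ \vol\{x:d(p,x)\le\tau\}\ge(c\delta/n)^n\ge e^{-D}. \]
Apply Proposition \ref{prop:dichotomy}, with $Z$ the last nontrivial term of the series $\Theta^j(Q)$. If $Q$ is trivial, we are in case (i).

In case (i), let $A$ be the abelian normal subgroup. Theorem \ref{thm:abelian} gives $\lambda(A)\le C\lambda$, while (\ref{eq:gap}) gives $\lambda(A)\eps^2\ge D^{-C}$. For large $b$ this is a contradiction.

In case (ii), consider $\Psi=(|\Phi_\theta|)_{\theta\in\Omega}:X\to\mathbb R^\Omega$. It is invariant under the preimage of $Z$, and
\[ \int|\nabla\Psi|^2\le\int|\nabla\Phi|^2=\lambda\int|\Psi|^2,\qquad|\Psi|\ge1-\delta. \]
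Its mean is a $Q$-invariant vector, so it has norm $|\Omega|^{-1/2}\int\sum_\theta|\Phi_\theta|\le D^{-1/2}+\delta$. Hence $\lambda(Z)\le(1+2/D)\lambda$. We can therefore pass to a new module, realizing $\lambda(Z)$, whose group is a quotient of $Q/Z$. This lowers $\ell(Q)$ by at least $1$.

Start with $\lambda=\lambda_1$. As $\dim V\le2e^D$, (F8) and Lemma \ref{lem:length} give $\ell(Q)\le C_2D$ for an absolute constant $C_2$. So case (ii) can occur at most $C_2D$ times. All eigenvalues met along the way are at most $C_1\lambda_1$, with $C_1=e^{2C_2}$. We must reach case (i), which completes the proof.
\end{proof}

\end{document}
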